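\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sa}{\mathsf a}
\newcommand{\h}{\mathsf h}
\newcommand{\pt}{\mathsf{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Quot}{\mathsf{Quot}}
\newcommand{\Pic}{\mathbf{Pic}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
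\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremstar}{Theorem 1$^*$}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\baselineskip=15pt

\title[Witten's formula on a surface]{Witten's formula and the level-rank symmetry for moduli spaces of sheaves on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express Verlinde numbers of moduli spaces of semistable sheaves of arbitrary rank on a regular surface as invariants of a Quot scheme. If $p_g=0$, the invariant is a virtual number of points. If $p_g>0$, it is an Euler characteristic whose form depends on the parity of $p_g$. This supplies for surfaces the missing vertex in the triangle of Verlinde, Quot and Segre invariants. It also proves the numerical form of Le Potier's strange duality, on every regular surface and for every pair of positive ranks, under an explicit positivity condition.
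\end{abstract}
\maketitle

\section{The Verlinde-Quot identity}

Let $S$ be a smooth complex projective surface with $H^1(\cO_S)=0$, canonical class $K$ and geometric genus $p$. Fix an ample divisor $H$ and a point $o\in S$. A {\it class} on $S$ is a choice of rank, determinant and Euler characteristic. For a class $u$ of positive rank, set $\nu(u)=c_1(u)/\rk u$ and $\mu(u)=\nu(u)\cdot H$, and define the discriminant $\Delta(u)$ by
$$\chi(u)=\rk u\,\big(P(\nu(u))-\Delta(u)\big),\qquad P(\nu)=\tfrac12\,\nu\cdot(\nu-K)+1+p.$$

Let $\fM_v$ be the stack of Gieseker semistable sheaves of class $v$, with its derived structure for fixed determinant and its universal sheaf $\cE$. Write $\pi$ for projections along $S$, and set
$$\alpha_\sM=R\pi_*(\cE\otimes\alpha),\qquad \alpha\in K(S).$$
Euler characteristics are always taken on derived spaces. In the absence of strictly semistable sheaves, they are the virtual Euler characteristics \cite{FG} of the moduli space $\sM_v$. If $\fM_v$ has the expected dimension, they are the ordinary Euler characteristics for line bundles which descend to $\sM_v$.

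Consider two classes $v,w$ of positive ranks $r,s$ with $\chi(v\cdot w)=0$. Each defines a line bundle on the moduli stack of the other,
$$\Theta_w=\det(w_\sM)^{-1}\to\fM_v,\qquad \Theta_v=\det(v_\sM)^{-1}\to\fM_w.$$
The Verlinde number $\chi(\fM_v,\Theta_w)$ has rank $r$ and level $s$. Put
$$n=r+s,\qquad L=\nu(v)+\nu(w),\qquad \alpha=v^\vee+w.$$

We call a vector bundle $V$ of rank $n$ {\it admissible} if, for $U=V$ and $U=V^\vee$, every subsheaf of $U$ of rank strictly between $0$ and $n$ has slope less than $\mu(U)-\max(0,K\cdot H)$. Admissible bundles exist in every class whose discriminant exceeds a bound depending on $S,H,n$. This follows from the existence of stable bundles and O'Grady's estimate for the $e$-unstable locus \cite[\S5.1, \S9.1]{HL}. For an admissible $V$ of class $v+w^\vee$, let
$$\sQ(V,v)=\{\varphi:V\to E,\ \ E\text{ torsion free of class }v,\ \ \coker\varphi\text{ torsion}\}.$$
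This is a projective scheme \cite{Li}; on a curve the same definition gives the Quot scheme of $V^\vee$. With the determinant fixed, it has virtual dimension $p$. We write $\Quot(V,v)$ for Grothendieck's scheme of quotients of class $v$. The result is simplest when $p=0$.

\begin{theorem}\label{main}
Let $p=0$ and $r\le s$. Assume $\gcd(r,c_1(v)\cdot H)=1$, and if $r=s$ assume also $\gcd(s,c_1(w)\cdot H)=1$. Write $L=\ell H+B$ with $B\cdot H=0$. There is a constant $C$, depending only on $S,H,r,s$, such that if
$$\ell\ge C\,\big(1+|B^2|+(s-r)|\Delta(v)|\big),$$
then admissible bundles $V$ of class $v+w^\vee$ exist, and for each of them
\begin{equation}\label{triangle}
\chi(\fM_v,\Theta_w)=\int_{[\sQ(V,v)]^\vir}1=\int_{[\sM_v]^\vir}s(\alpha_\sM)=\chi(\fM_w,\Theta_v).
\end{equation}
If $r<s$, one may replace $\sQ(V,v)$ by $\Quot(V,v)$.
\end{theorem}

In particular, if $r<s$ and $\Quot(V,v)$ is finite, its length is the Verlinde number. When $p>0$ the Quot scheme has positive virtual dimension, and an insertion is needed. In return, the coprimality conditions disappear. Let $\cF^\vee\to V\to\cE$ be the universal triangle on $\sQ(V,v)\times S$, let $\cE_o,\cF_o$ be the derived restrictions to $o$, and define $\Theta_w$ from $\cE$ as before.

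\begin{theoremstar}
Let $p>0$.

(i) If $L\cdot H>0$, then for every admissible bundle $V$ of class $v+w^\vee$,
\begin{equation}\label{witten}
\chi(\fM_v,\Theta_w)=
\begin{cases}
\chi\big(\sQ(V,v),\,\Theta_w\big)& p\text{ even},\\[3pt]
\frac1{r+s}\,\chi\big(\sQ(V,v),\,\Theta_w\otimes(\cF_o-\cE_o^\vee)\big)& p\text{ odd}.
\end{cases}
\end{equation}

(ii) Let $r\le s$. There is a constant $C$, depending only on $S,H,r,s$, such that if $L-\ell H$ is nef for some $\ell\ge C\,(1+(s-r)|\Delta(v)|)$, then admissible bundles of class $v+w^\vee$ exist, and
$$\chi(\fM_v,\Theta_w)=\chi(\fM_w,\Theta_v).$$
If moreover $s-r>p$, one may replace $\sQ(V,v)$ by $\Quot(V,v)$ in \eqref{witten}.
\end{theoremstar}

For equal ranks, neither theorem restricts the two discriminants separately. For unequal ranks a restriction is necessary: in Section \ref{examples} we show that the symmetry fails on $\mathbb P^2$ for pairs with $\Delta(v)=2\ell+3$.

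On a curve, the Verlinde number is a Quot scheme intersection by Witten's formula \cite{W,MO1}, and Marian \cite{M} deduced that it is a Segre number. The last section of \cite{M} asks for the Quot scheme intersection on a surface. Formulas \eqref{triangle} and \eqref{witten} answer this for regular surfaces. The proof has two parts. Theorem \ref{wall} connects the Quot scheme, with no wall-crossing corrections, to virtual projective bundles over $\fM_v$ and $\fM_w$. Theorem \ref{vanishing}, a vanishing theorem, identifies the resulting invariants with Verlinde numbers and accounts for the parity of $p$. Earlier work is discussed in the last section.

\section{The Quot scheme and the moduli spaces of stable pairs}

Fix an admissible bundle $V$ and a class $u$ of rank $k$, with $0<k<n$. Let $\fT(V,u)$ be the derived stack of morphisms $\varphi:V\to E$ to perfect complexes of class $u$. Dualizing the triangle $F^\vee\to V\to E$ gives
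$$\fT(V,u)=\fT(V^\vee,u'),\qquad u'=[V^\vee]-u^\vee.$$
A perfect complex on this stack will be called {\it universal}.

Each component of the derived Picard scheme $\Pic$ of $S$ is the spectrum of an exterior algebra on $p$ generators of degree $-1$. To fix the determinant is to take the derived fibre of the determinant map over the closed point \cite{STV}. The spaces of pairs below are open in this fibre of $\fT(V,u)$.

For a nonzero sheaf $E$, let $\h(E)$ be its Hilbert polynomial divided by the leading coefficient. We order monic polynomials by declaring those of lower degree to be larger, and comparing those of equal degree at large arguments. For $\h(u)\le\delta\le1$, let $\sP^\delta(V,u)$ be the stack of nonzero maps $\varphi:V\to E$ to a sheaf, such that
\begin{equation}\label{stab}
\h(E')\le\delta\le\h(E'')
\end{equation}
for all nonzero subsheaves $E'\subset E$ and nonzero quotients $E''$ of $\coker\varphi$. Making the first inequality strict defines $\sP^{\delta-}$, and making the second strict defines $\sP^{\delta+}$.

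\begin{lemma}\label{bounded}
The pairs which lie in $\sP^\delta(V,u)$ for some $\delta$ form a bounded family, which is empty unless $\mu(u)>\mu(V)$. Each $\sP^\delta(V,u)$ is quasi-smooth. With $\lambda=\nu(u)-\nu(V)$, its virtual dimension is
\begin{equation}\label{vd}
e(u)=kn\big(P(\lambda)-\Delta(V)\big)-k(n-2k)\Delta(u)-k^2(1+p)+p.
\end{equation}
\end{lemma}

\begin{proof}
Let $E''$ be the last Harder-Narasimhan quotient of $E$. The map $V\to E''$ is nonzero, since otherwise $\h(E'')\ge\delta\ge\h(E)$, whence $E''=E$ and $\varphi=0$. Thus all nonzero torsion free quotients of $E$ have slope greater than $\mu(V)$. By admissibility, $\Hom(E,V\otimes K)=0$, that is, $\Ext^2(V,E)=0$. So the forgetful map to the quasi-smooth stack of sheaves with fixed determinant is quasi-smooth. The virtual dimension is $\chi(V,u)-\chi(u,u)+p$, which equals \eqref{vd}.

Recall that pure sheaves of fixed dimension and multiplicity form a bounded family if the maximal slope is bounded above and the coefficients of the Hilbert polynomial are bounded below \cite[Theorem 4.4]{La}. This settles the case of torsion free $E$. If $E$ has torsion $T\ne0$, then $Z=\coker\varphi$ is torsion by \eqref{stab}. The sheaves $\ker\varphi\subset V$ and $E/T$ have fixed ranks, bounded degrees and bounded maximal slopes, so their Euler characteristics are bounded above. Hence $\deg Z$ and $\deg T$ are bounded, $\chi(Z)$ is bounded above, and $\chi(T)$ is bounded below. If $Z$ has finite length, the image of $\varphi$ lies in one of finitely many Quot schemes. If $\dim Z=1$, then $\delta\le\h(Z)$ shows that $T$ is pure of dimension one with bounded maximal slope. Then $T$, and therefore $E/T$, are bounded.
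\end{proof}

Consequently the largest $\h(E')$ and the smallest $\h(E'')$ in \eqref{stab} take finitely many values. We call these values, together with $\h(u)$ and $1$, the {\it walls}. Consecutive walls $\delta<\delta'$ bound a {\it chamber} $\sP^{\delta+}=\sP^{\delta'-}$. The first chamber $\sP^{\h(u)+}$ is projective \cite{Li}, and its sheaves $E$ are semistable. The chamber following the last quadratic wall is $\sQ(V,u)$. The last chamber $\sP^{1-}$ consists of pairs such that $E$ has no zero-dimensional subsheaves and $\coker\varphi$ has finite length. Beyond it lies $\sP^{1+}=\Quot(V,u)$.

\begin{lemma}\label{dual}
We have $\sP^{1-}(V,u)=\sQ(V^\vee,u')$.
\end{lemma}

\begin{proof}
Let $V^\vee\to F$ lie in $\sQ(V^\vee,u')$. The complex $F^\vee$ lies in degrees $0,1$, its $\mathcal H^1$ has finite length, and its $\mathcal H^0$ injects into $V$. So $E$ is a sheaf and $\coker\varphi$ has finite length. Also $\mathcal Ext^2(E,\cO)=\mathcal H^2(E^\vee)=0$, so $E$ has no zero-dimensional subsheaves.

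Conversely, for a pair in $\sP^{1-}$, the complex $E^\vee$ lies in degrees $0,1$, its $\mathcal H^1$ is torsion, and its $\mathcal H^0$ injects into $V^\vee$. So $F$ is a sheaf and $V^\vee\to F$ has torsion cokernel. Finally $F$ is torsion free, because $\mathcal Ext^2(F,\cO)=0$ and $\mathcal Ext^1(F,\cO)=\coker\varphi$ has finite length.
\end{proof}

The stack $\sP^\delta(V,u)$ has two stratifications. For the first, take the largest quotient $T$ of $\coker\varphi$ with $\h(T)=\delta$, and let $E_0=\ker(E\to T)$. For the second, defined when $\delta>\h(u)$, take the largest subsheaf $T\subset E$ with $\h(T)=\delta$, and let $E_0=E/T$. In each case $T$ is semistable or zero, and $V\to E_0$ lies in $\sP^{\delta+}$, respectively $\sP^{\delta-}$.

We index the strata by the class $t$ of $T$ and order them by its multiplicity. After the higher strata are removed, the stack of pairs filtered in this way is closed in a relative Quot scheme over $\sP^\delta$. It maps injectively to $\sP^\delta$. The map is unramified, since $\Hom(\coker(V\to E_0),T)=0$, respectively $\Hom(T,E_0)=0$. It is therefore a closed immersion, so we have two finite $\Theta$-stratifications in the sense of \cite{H2}. The open strata are $\sP^{\delta\pm}(V,u)$. The centres $\fZ_t^\pm$ parametrize direct sums $(V\to E_0)\oplus T$ with $\det E_0\otimes\det T$ fixed. We write $\fN_t$ for the quasi-smooth stack of semistable sheaves of class $t$, with the determinant not fixed.

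\begin{lemma}
The stacks $\sP^{\delta\pm}(V,u)$ are proper derived algebraic spaces.
\end{lemma}

\begin{proof}
For two pairs in the same $\sP^{\delta\pm}$, there is no nonzero map from the cokernel of one to the sheaf of the other. So automorphisms are trivial. Likewise, a generic isomorphism of two families over a discrete valuation ring has no pole, as its leading term would be such a map. This proves separatedness.

For the existence of limits we use induction on the rank and degree of $u$, and descending induction on the wall $\delta$, starting from the Quot schemes $\sP^{1+}$ of all classes. A point of $\sP^\delta(V,u)$ over the fraction field is an extension of a semistable sheaf $T$ by a pair in $\sP^{\delta+}(V,u-t)$. After a finite base change both have limits, and so does the extension class once it is rescaled. Thus limits exist in $\sP^\delta(V,u)$. By semistable reduction for $\Theta$-stratifications \cite[Theorem 6.5]{AHH}, a family with generic point in the open stratum $\sP^{\delta-}$ can be modified, after base change, to lie entirely in it.
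\end{proof}

\section{The wall-crossing formula}

We use Halpern-Leistner's virtual non-abelian localization theorem (\cite[Theorem 5.1]{H1}, \cite{H2}). Let $\mathfrak X$ be a quasi-smooth derived stack of finite type with affine diagonal. Suppose it has a $\Theta$-stratification whose open stratum $\mathfrak X^\circ$ and centres $\fZ_i$ have proper good moduli spaces. Then every perfect complex $G$ has finite-dimensional cohomology, and
\begin{equation}\label{nal}
\chi(\mathfrak X,G)=\chi(\mathfrak X^\circ,G)+\sum_i(-1)^{\rk N_i}\chi\big(\fZ_i,\,G\otimes\det N_i\otimes\Sym(N_i\oplus A_i^\vee)\big).
\end{equation}
Here $N_i$ and $A_i$ are the repelling and attracting parts of the tangent complex along $\fZ_i$. Only the part of weight zero for the one-parameter subgroup of the stratum contributes, and this part is perfect.

\begin{lemma}\label{terms}
Apply \eqref{nal} to a universal $G$ and to either stratification of $\sP^\delta(V,u)$.

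(a) The term of $\fZ_t^\pm$ is an integer combination of numbers $\chi(\sP^{\delta\pm}(V,u-t),G')$ with $G'$ universal.

(b) If $p>0$ and $\rk t>0$, this term is zero.
\end{lemma}

\begin{proof}
(a) The structure sheaf of $\fN_t$ is a finite extension of shifts of coherent sheaves on the classical truncation $\fN_t^{\rm cl}$. The map $\fN_t^{\rm cl}\to\Pic$ factors through a reduced point. So the base change of $\fZ_t^\pm$ to $\fN_t^{\rm cl}$ is $\sP^{\delta\pm}(V,u-t)\times\fN_t^{\rm cl}$. In terms of the triangle $F_0^\vee\to V\to E_0$, the moving parts of the tangent complex are
\begin{equation}\label{moving}
R\Hom(F_0^\vee,T)\quad\text{and}\quad R\Hom(T,E_0)[1].
\end{equation}
Hence the integrand is defined on all of $\fT(V,u-t)\times\fN_t^{\rm cl}$. Tensor its weight zero part with one of the coherent sheaves above, and push forward to $\fT(V,u-t)$. The result $G'$ is perfect. Indeed, over an affine base, perfect complexes on the product are generated by external products, and coherent sheaves on $\fN_t^{\rm cl}$ have finite-dimensional cohomology.

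(b) Consider $\det T:\fZ_t^\pm\to\Pic$. Its fibre $\sP^{\delta\pm}(V,u-t)\times\fM_t$ is quasi-smooth with a proper good moduli space. Filter the exterior algebra $\cO_{\Pic}$ by shifts of its residue field. The Euler characteristic on $\fZ^\pm_t$ is then $\sum_i(-1)^i\binom pi=0$ times the finite Euler characteristic on the fibre.
\end{proof}

Part (b) is the mechanism behind Mochizuki's vanishing of wall terms \cite{Mo}. The other walls are handled by a dimension estimate.

\begin{theorem}\label{wall}
Let $V$ be admissible of class $v+w^\vee$, and let $G$ be universal.

(a) If $p>0$, then $\chi(\sP^{\h(v)}(V,v),G)=\chi(\sQ(V,v),G)$.

(b) Under the hypotheses of Theorem \ref{main} or of Theorem 1$^*$(ii), such bundles $V$ exist, and $G$ has the same Euler characteristic on
$$\sP^{\h(v)}(V,v),\qquad \sQ(V,v),\qquad \sQ(V^\vee,w),\qquad \sP^{\h(w)}(V^\vee,w).$$
If $s-r>p$, the list can be extended by $\Quot(V,v)$.
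\end{theorem}

\begin{proof}
Part (a) follows from Lemma \ref{terms}(b), as only quadratic walls are involved.

For (b), note that $\nu(v)-\nu(V)=\frac snL$, and that $e(v)=p$ by orthogonality. So \eqref{vd} gives
\begin{equation}\label{discV}
\Delta(V)=P\big(\tfrac snL\big)-\tfrac rn(1+p)-\tfrac{s-r}n\Delta(v).
\end{equation}
This is large when $C$ is large, so admissible bundles exist.

Call a space of pairs {\it null} if all universal complexes have Euler characteristic zero on it. We claim that
\begin{equation}\label{criterion}
\sP^{\h(u)+}(V,u)\ \text{ is null if }\ k\le n/2\ \text{ and }\ P(\lambda)\le\Delta(V).
\end{equation}
If $\Delta(u)<0$, the space is empty by the Bogomolov inequality. Otherwise $e(u)<0$ by \eqref{vd}, and the virtual Riemann-Roch theorem \cite{FG} gives the claim. The same criterion applies to $V^\vee$.

\medskip
{\it The case $p>0$.} Consider the classes $u$ of rank $r$ such that $c_1(v)-c_1(u)$ is effective and nonzero. We show by induction on the degree that all their chambers are null. By Lemma \ref{bounded} we may assume $\lambda\cdot H>0$. Quadratic walls contribute nothing, and linear walls lead to classes of the same kind and of smaller degree. So it suffices to verify \eqref{criterion}.

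Put $D=\nu(v)-\nu(u)$ and $A=\frac snL-\frac12K$. For large $\ell$ the class $A-\frac\ell4H$ is nef, and
$$P\big(\tfrac snL\big)-P(\lambda)=A\cdot D-\tfrac12D^2=\tfrac12A^2-\tfrac12(A-D)^2.$$
If $A\cdot D\le A^2$, the Hodge index theorem gives $D^2\le A\cdot D$, and the expression is at least $\ell/8r$. If $A\cdot D>A^2$, then either $(A-D)^2\le0$, or $A-D$ lies in the negative light cone. In the latter case $-\frac12K\cdot H<(A-D)\cdot H<0$. Either way $(A-D)^2$ is bounded above by a constant, while $A^2\ge\ell^2/16$. By \eqref{discV}, we obtain $P(\lambda)\le\Delta(V)$ for large $C$.

By Lemma \ref{terms}(a), the linear walls of $(V,v)$ contribute nothing. Lemma \ref{dual} and part (a), applied to both $V$ and $V^\vee$, now identify the four Euler characteristics.

\medskip
{\it The case $p=0$.} Define the {\it height} of $(V,u)$ to be
$$\frac{\Phi(u)}{\min(k,n-k)},\qquad\text{where}\quad\Phi(u)=k\big(\mu(u)-\mu(V)\big).$$
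Both $\Phi$ and the height are the same for $(V^\vee,u')$. Heights are multiples of $\epsilon=1/(n\cdot n!)$, and $(V,v)$ has height $h_0=\frac sn\ell H^2$.

Suppose $\Phi(u)>0$, and pass from $u$ to $u-t$ at a wall $\delta<1$. Either the rank drops and the slope does not increase, or the rank is unchanged and the slope drops. In both cases $\Phi$ and $\Phi/(n-k)$ decrease, and $\Phi/k$ does not increase. So the height does not increase.

We show by induction on $\Phi$ that, for heights less than $h_0$, all chambers of $(V,u)$ and of $(V^\vee,u')$ are null. They are empty if $\Phi\le0$. Otherwise, by the induction hypothesis and Lemmas \ref{terms}(a) and \ref{dual}, they all have the same Euler characteristics. It suffices to verify \eqref{criterion} on a side where $k\le n/2$. There the height is $h=\lambda\cdot H$, and the Hodge index theorem gives
$$P(\lambda)\le P_H(h):=\frac{(h-\frac12K\cdot H)^2}{2H^2}-\frac{K^2}8+1.$$
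There are positive constants $c,c'$, depending on $S,H,n$, such that for large $\ell$ and $0<h\le h_0-\epsilon$,
$$P_H(h)\le P_H(h_0)-c\,\ell,\qquad P\big(\tfrac snL\big)\ge P_H(h_0)-c'(1+|B^2|).$$
By \eqref{discV}, we again obtain $P(\lambda)\le\Delta(V)$ for large $C$.

Every wall $\delta<1$ of $(V,v)$ or $(V^\vee,w)$, including the first, leads to a height less than $h_0$. For $v$, and for $w$ when $r=s$, the slope drops strictly by coprimality. For $w$ when $r<s$, we already have $\Phi/s<\Phi/r=h_0$. So no wall contributes, and the four Euler characteristics agree.

\medskip
Finally, for any $p$, the wall $\delta=1$ of $(V,v)$ involves sheaves $T$ of finite length $m>0$. The projective schemes $\sP^{1\pm}(V,v-t)$ have virtual dimension $p-m(s-r)$. They are null if $s-r>p$.
\end{proof}

\section{A vanishing theorem}

Let $D$ be a formal polynomial in the Adams operations $\psi^k(\beta_\sM)$, where $k\ge1$ and $\beta\in K(S)$. Let $\partial$ be the derivation with $\partial\psi^1(\beta_\sM)=\rk\beta$ and $\partial\psi^k(\beta_\sM)=0$ for $k>1$. For a $K$-class $G$ on $\fM_v$, put
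$$\langle G\rangle=\chi\big(\fM_v,\,\det(v^\vee)_\sM\otimes G\big).$$
Only the part of $G$ on which the scalars act with weight $-\chi(v,v)$ contributes.

\begin{theorem}\label{vanishing}
For every class $v$ of positive rank and every $D$ as above,
$$\langle D\rangle=0\ \text{ if $p$ is even},\qquad \langle\partial D-2\,\cE_o^\vee\cdot D\rangle=0\ \text{ if $p$ is odd}.$$
\end{theorem}

We first deduce the main results. Let $W$ be a perfect complex of amplitude $[0,1]$ on a stack of sheaves $\fM$, on which the scalars act with weight $\pm1$. Let $W^\circ$ be the complement of the zero section in its derived total space. Then
\begin{equation}\label{push}
\chi(W^\circ,G)=\chi\Big(\fM,\,G\otimes\big(\Sym W^\vee-(-1)^{\rk W}\det W\otimes\Sym W\big)\Big).
\end{equation}
For a vector bundle this is the cohomology of projective space. For $W=[W^0\to W^1]$, one multiplies the formula for $W^0$ by the Koszul complex of $W^1$.

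\begin{proof}[Proof of Theorems \ref{main} and 1$^*$]
Take $W=R\pi_*(\cE\otimes V^\vee)$, which represents $\alpha_\sM$. It has amplitude $[0,1]$, because $V$ is admissible and $\mu(v)>\mu(V)$. We have
$$W^\circ=\sP^{\h(v)}(V,v),\qquad\Theta_w\otimes\det W=\det(v^\vee)_\sM.$$
Let $I=1$ for $p$ even. For $p$ odd, let $I=\frac1n(n-2\cE_o^\vee)$, which equals $\frac1n(\cF_o-\cE_o^\vee)$ on the spaces of pairs. By \eqref{push},
$$\chi(W^\circ,\Theta_w\otimes I)=\chi(\fM_v,\Theta_w)\pm\langle I\cdot\Sym W\rangle.$$
Since $\partial\Sym^{j+1}W=n\Sym^jW$, the last term vanishes by Theorem \ref{vanishing}. Theorem \ref{wall} now gives \eqref{witten}, the first equality of \eqref{triangle}, and their versions for $\Quot(V,v)$. In Theorem \ref{main}, $W^\circ$ is the virtual projective bundle of $W$ over $\sM_v$, and its virtual class has degree $\int_{[\sM_v]^\vir}s(W)$.

For the symmetry, use Theorem \ref{wall} to evaluate $\Theta_w\otimes I$ on $\sQ(V^\vee,w)$. The virtual canonical bundle there is $\det R\pi_*(\cE\otimes\cF)^{-1}$. As $S$ has no odd rational cohomology, its first Chern class is that of $\Theta_w\otimes\Theta_v$. By virtual Serre duality \cite{FG},
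$$\chi\big(\sQ(V^\vee,w),\,\Theta_w\otimes I\big)=\chi\big(\sQ(V^\vee,w),\,\Theta_v\otimes(-1)^pI^\vee\big).$$
The class $(-1)^pI^\vee$ is $I$ with $\cE$ and $\cF$ exchanged. So the right side equals $\chi(\fM_w,\Theta_v)$, by the preceding paragraph applied to $(V^\vee,w)$.
\end{proof}

The rest of this section proves Theorem \ref{vanishing}.

\subsection{Reduction to large discriminant}
We use induction on $r$. Let $\fM_v^\mu$ be the stack of slope semistable sheaves. We first show that Theorem \ref{vanishing} is equivalent to the same statement on $\fM_v^\mu$. Apply \eqref{nal} to the Gieseker Harder-Narasimhan stratification of $\fM_v^\mu$. A centre $\fZ$ parametrizes sums $E_1\oplus\dots\oplus E_m$ of semistable sheaves of classes $u_i$ of positive rank, with $m\ge2$. If $p>0$, its term vanishes by the proof of Lemma \ref{terms}(b).

If $p=0$, then $\fZ=\prod\fM_{u_i}$. The Euler characteristic of a class built from the universal sheaves depends only on its equivariant Chern character. To see this, write $\fZ^{\rm cl}=R^{ss}/\Gamma$, with $R$ closed in a product of Quot schemes and $\Gamma$ a product of general linear groups. Extend the homotopy sheaves of $\cO_\fZ$ equivariantly to $R$, and twist by the $j$th power of an ample bundle on the GIT quotient. The Euler characteristic is a polynomial in $j$. For large $j$ it is the invariant part of an Euler characteristic on $R$, to which equivariant Riemann-Roch applies.

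We may therefore use the K\"unneth decomposition of the diagonal of $S$, whose cohomology is algebraic. We have
$$N=\bigoplus_{i<j}R\Hom(E_i,E_j)[1],\qquad A^\vee=\bigoplus_{i<j}R\Hom(E_i,E_j\otimes K)[1].$$
So the integrand is a sum of external products, whose last factors are $\det(u_m^\vee)_\sM$ times polynomials in the $\psi^k(\beta_\sM)$. The term of $\fZ$ vanishes by the induction hypothesis.

Next let $v'=v-[\mathbb C_o]$, and consider the derived stack of Hecke modifications
$$0\to E'\to E\to\mathbb C_o\to0$$
of slope semistable sheaves, as in \cite{N}. It equals $(\cE_o^\vee)^\circ$ over $\fM^\mu_v$, and $(\cE'_o[-1])^\circ$ over $\fM^\mu_{v'}$. On it, $\cE_o=\cE'_o$ in $K$-theory, and $\det(v^\vee)_\sM=\det(v'^\vee)_\sM\otimes\det\cE'_o$.

Apply \eqref{push} in both ways to the integrand of Theorem \ref{vanishing}, taken of total weight zero. Over $\fM_v^\mu$ only the term $\Sym^0$ contributes. In terms of $\cE'$ the integrand has weights at most $-r$, so over $\fM^\mu_{v'}$ only the second term of \eqref{push} contributes. We find that the quantity in the theorem for $(\fM^\mu_v,D)$ equals the one for $(\fM^\mu_{v'},D')$, where
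$$D'=(-1)^{r+1}\,D\big|_{\psi^k(\beta_\sM)\mapsto\psi^k(\beta_\sM)+\rk\beta}\cdot\sum_j(-1)^j\Lambda^j\cE'_o.$$
For odd $p$ this uses that $D\mapsto D'$ commutes with $\partial$, which holds since $\cE'_o=(\mathbb C_o)_\sM$ and $\rk\mathbb C_o=0$.

After repeating this step, we may assume that $\Delta(v)\gg0$ and $\gcd(r,\chi(v))=1$. Then $\sM=\sM_v$ is a fine projective moduli space. It is normal, and a local complete intersection of the expected dimension $d$ \cite[\S9.3]{HL}.

\subsection{Integration by parts}
Write
$$\mathfrak a=R\pi_*R\mathcal End(\cE)=\mathfrak g\oplus\big(H^*(\cO_S)\otimes\cO_\sM\big),$$
with $\mathfrak g$ the trace-free part. The Atiyah class of $\cE$ has components along $\sM$ and along $S$. Let $\phi$ be the trace-free part of the first, and let $\theta$ be the second. By naturality, $\theta$ commutes with all endomorphisms of $\cE$ having coefficients pulled back from $\sM$. We normalize signs so that
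$$\tr e^{\phi+\theta}=\ch\big(\cE\otimes\det\cE_o^{-1/r}\big)=:\ch.$$
The twist does not affect expressions of weight zero.

Let $\mathbb L$ be the cotangent complex of $\sM$. The class $\phi$ defines the obstruction theory $\mathfrak g^\vee\to\mathbb L[1]$ of \cite{HT}. This is an isomorphism, because $\sM$ is a reduced local complete intersection of the expected dimension. We regard elements of $\mathbb H^*(\Sym\mathfrak g^\vee)$ as functions on $\mathfrak g$, and elements of $\mathbb H^*(\Sym\mathfrak g^\vee\otimes\mathfrak g)$ as vector fields. Then $\phi$ is the tautological point of $\mathfrak g$. Differentiation and divergence are contractions of tensors, and satisfy $\dv(DX)=X(D)+D\dv X$.

To define $\int_\sM D$, pull the component of $D$ in $\mathbb H^d(\Lambda^d\mathbb L)$ back to a resolution and integrate. Then
\begin{equation}\label{stokes}
\int_\sM\dv X=0\quad\text{for every vector field }X.
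\end{equation}
Indeed, the relevant component of $X$ lies in $\mathbb H^d(\Lambda^{d+1}\mathbb L\otimes\mathbb L^\vee)$. This group is zero: the complex lies in degrees at most $1$ and is supported on the singular locus, of dimension at most $d-2$.

For $g\in\mathbb C[[y]]$ and $\gamma\in H^*(S)$, define
$$\Omega_g=\tr\big(g(\phi)e^\theta\big),\qquad\Omega_g^*=\tr\big(g(\phi)e^{-\theta}\big),\qquad\tau_g(\gamma)=\int_S\gamma\,\Omega_g.$$
For $\gamma\in H^{a,b}(S)$ we have $\tau_{y^k}(\gamma)=k!\int_S\gamma\ch_{k+2-a}$. All these classes are even. Let $\mathbb D$ be the algebra generated by symbols $\tau_{y^k}(\gamma)$, linear in $\gamma$, completed with respect to the degree $k$. We impose only the relations $\tau_1(\gamma)=\int_S\gamma\ch(v)$ for $a\ge b$. For $\eta\in H^*(\cO_S)$, define a derivation $\sR_f^\eta$ of $\mathbb D$ and a linear map $\sT^\eta:\mathbb C[[y_1,y_2]]\to\mathbb D$ by
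$$\sR_f^\eta\,\tau_g(\gamma)=\tau_{fg'}(\eta\gamma),\qquad\sT^\eta\big(g_1(y_1)g_2(y_2)\big)=\int_S\eta\,\Omega_{g_1}^*\Omega_{g_2}\td S,$$
and put
$$\sL_f^\eta=\sR_f^\eta+\sT^\eta\Big(\frac{f(y_1)-f(y_2)}{y_1-y_2}\Big).$$

The Cardy formula \cite{CW,R} states that an endomorphism $a$ of a perfect complex $G$ on $S$ has trace $\int_S\tr(a\,e^{\theta_G})\td S$ on $R\Gamma(G)$. Apart from Grothendieck duality, its one ingredient is the identification of a morphism $\cO_\Delta\to\Delta_*K[2]$ on $S\times S$ with the Todd class. It therefore holds over any base, and for $a$ with coefficients pulled back from the base. For $G=\cE^\vee\otimes\cE$, it says that $\sT^\eta(g_1g_2)$ is the trace of $b\mapsto\eta\,g_2(\phi)\,b\,g_1(\phi)$ on $\mathfrak a$.

Choose a basis $\sigma_1,\dots,\sigma_p$ of $H^{2,0}(S)$ with $\int\sigma_i\bar\sigma_j=\delta_{ij}$. Let $(\eta_j)=(1,\bar\sigma_1,\dots,\bar\sigma_p)$, with dual basis $(\eta^j)=(\pt,\sigma_1,\dots,\sigma_p)$.

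\begin{proposition}\label{ward}
For all $\eta\in H^*(\cO_S)$, $f\in\mathbb C[[y]]$ and $D\in\mathbb D$,
$$\int_\sM\sL_f^\eta D=\frac1r\sum_j\int_\sM\sL_1^{\eta_j}\big(\tau_f(\eta\eta^j)\,D\big).$$
\end{proposition}

For $\eta=1$ these are the Virasoro constraints of \cite{Mr,vB,BLM}. We also need the case $\eta\in H^2(\cO_S)$.

\begin{proof}
Let $X$ be the trace-free part of $\eta f(\phi)$, namely
$$X=\eta f(\phi)-\frac1r\sum_j\tau_f(\eta\eta^j)\,\eta_j.$$
The derivative of $\Omega_g$ along $X$ is $\tr(Xg'(\phi)e^\theta)$. Hence
$$X(D)=\sR_f^\eta D-\frac1r\sum_j\tau_f(\eta\eta^j)\,\sR_1^{\eta_j}D.$$
The differential of $\phi\mapsto\eta f(\phi)$ is an endomorphism of $\mathfrak a$, and $\dv X$ is the trace of its block on $\mathfrak g$. By the Cardy formula, its full trace is the $\sT^\eta$ term of $\sL_f^\eta$. Its block on $H^*(\cO_S)$ is $\eta'\mapsto\frac1r\tr(\eta\eta'f'(\phi))$, with trace $\frac1r\sum_j\sR_1^{\eta_j}\tau_f(\eta\eta^j)$. Now apply \eqref{stokes} to $DX$.
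\end{proof}

\subsection{A change of variable}
Put $x=e^y$. We say that $D\in\mathbb D$ has {\it weight} $m$ if $\sR^1_1D=mD$, so that $\tau_{x^k}(\gamma)$ has weight $k$. By Grothendieck-Riemann-Roch,
$$\ch\psi^k(\beta_\sM)=\tau_{x^k}(\ch\beta\,\td S),\qquad\ch\cE_o^\vee=\tau_{1/x}(\pt).$$
Set
$$\sJ=\exp\sT^1\Big(\log\frac{x_2-x_1}{y_2-y_1}\Big)=\exp\sT^1\Big(y_2+\log\frac{1-e^{y_1-y_2}}{y_2-y_1}\Big).$$
On $\sM$ we have $\sT^1(e^{y_2-y_1})=\ch\mathfrak a$. Since $\tau_y(\sigma_i)=0$ on $\sM$, we also have $\sT^1(y_2)=c_1((v^\vee)_\sM)$. Thus $\sJ$ represents $\ch(\det(v^\vee)_\sM)\td\sM$. By Riemann-Roch, we may extend the bracket by setting $\langle D\rangle=\int_\sM\sJ D$ in weight $-\chi(v,v)$, and $\langle D\rangle=0$ in all other weights.

We have $\sR_f^\eta\,\sT^1(g)=\sT^\eta\big((f(y_1)\partial_{y_1}+f(y_2)\partial_{y_2})g\big)$. Hence, for a Laurent polynomial $F(x)$,
$$\widetilde\sL_F^\eta:=\sJ^{-1}\sL^\eta_{F/x}\,\sJ=\sR^\eta_{F/x}+\sT^\eta\Big(\frac{F(x_1)-F(x_2)}{x_1-x_2}\Big).$$
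The first term sends $\tau_g(\gamma)$ to $\tau_{Fg'}(\eta\gamma)$, where from now on the prime denotes $d/dx$. The operator $\widetilde\sL^1_x$ is the weight plus $\chi(v,v)$, so the bracket vanishes on its image. Proposition \ref{ward} therefore gives, for $\sigma$ any one of the $\sigma_i$,
\begin{align}
\langle\widetilde\sL_1^1D\rangle&=\frac1r\sum_{i=1}^p\big\langle\widetilde\sL_x^{\bar\sigma_i}\big(\tau_{1/x}(\sigma_i)D\big)\big\rangle,\label{W1}\\
\langle\widetilde\sL_F^{\bar\sigma}D\rangle&=\frac1r\big\langle\widetilde\sL_x^{\bar\sigma}\big(\tau_{F/x}(\pt)D\big)\big\rangle.\label{W2}
\end{align}

Introduce the centred variables
$$z=\tau_x(\pt)/r,\qquad\xi=x-z,\qquad b_k(\gamma)=\tau_{\xi^k}(\gamma),$$
where $z$ is treated as a scalar in expanding $\xi^k$. The element $z$ is invertible of weight one. The element $b_k(\gamma)$ has weight $k$ and lies in degrees at least $k$. Also $b_0(\pt)=r$ and $b_1(\pt)=0$.

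Let $\gamma$ run through a homogeneous basis of the real classes of type $(a,a)$ containing $1$ and $\pt$. Let $\mathbb A$ be the real polynomial algebra on the $\tau_{x^k}(\gamma)$, $k\ge1$. It contains the Chern characters of the polynomials in Theorem \ref{vanishing}. We have $\mathbb A=\mathbb B[z]$, where $\mathbb B$ is the polynomial algebra on the $b_k(\gamma)$, $k\ge1$, other than $b_1(\pt)$. Let $\widehat{\mathbb A}$ be the span of the series $\sum_{j\ge0}\beta_jz^{m-j}$, with $m\in\mathbb Z$ and $\beta_j\in\mathbb B$ of weight $j$. These series converge in $\mathbb D$, and the bracket kills the terms with $j>d$. On $\widehat{\mathbb A}$, the operator $\widetilde\sL_1^1$ is $\partial_z$.

\subsection{Solving the constraints}
Consider the commuting operators on $\mathbb B$
$$Y_k=2b_k(\pt)\quad(k\ge0),\qquad Y_{-k}=k\,\frac{\partial}{\partial b_k(1)}\quad(k>0),$$
and put $Y=\sum_{k\in\mathbb Z}Y_k\xi^{-k-1}$. The operator $Y_k$ has weight $k$, and $Y_0=2r$. Any homogeneous power series in the $Y_k$, $k\ne0$, acts on $\mathbb B$, since only finitely many of its monomials are nonzero on a given element. Splitting $\log(\xi Y/2r)$ into its negative and nonnegative powers of $\xi$, we obtain a factorization
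$$Y=Y_+/\rho,\qquad\rho=\xi+\rho_1+\rho_2\,\xi^{-1}+\cdots,$$
where $\rho_j$ has weight $j$ and $Y_+$ is an invertible power series in $\xi$.

Let $\mathcal R$ be the commutative ring of operators on $\widehat{\mathbb A}$ spanned by the series $\sum_jr_jz^{m-j}$, where $j$ is bounded below and $r_j$ is a power series of weight $j$ in the $Y_k$. Substitute $\xi=x-z$ in $\rho$, and expand at $x=0$:
$$\rho=\rho_*\,\varrho(x),\qquad\varrho=1+\varrho_1x+\cdots,\qquad\kappa=1/\varrho=1+\kappa_1x+\cdots.$$
All coefficients lie in $\mathcal R$. The operator $\rho_*$ is invertible, and $[\partial_z,\rho_*]=-\varrho_1\rho_*$. Write $Z\equiv0$ if $\langle ZD\rangle=0$ for all $D\in\widehat{\mathbb A}$. Such operators $Z$ form an ideal of $\mathcal R$.

\begin{proposition}\label{solve}
(a) We have $\langle\rho_*^{-p}D\rangle=0$ for all $D\in\mathbb A$.

(b) If $p>0$, there is an operator $Q\in\mathcal R$ preserving $\mathbb A$ with $\rho_*^2\equiv Q$.
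\end{proposition}

\begin{proof}
Assume first $p>0$. For $j\ge1$ and $D\in\widehat{\mathbb A}$, put
$$\sa_j=\tau_{x^{-j}}(\sigma),\qquad\sa_j'=\tau_{x^{-j}}(\bar\sigma),\qquad c_j(D)=\frac1r\big\langle\widetilde\sL_x^{\bar\sigma}(\sa_jD)\big\rangle.$$
Let $U=\sum_{k\ge0}b_k(\bar\sigma)\xi^{-k-1}$. Let $\Res$ extract the coefficient of $\xi^{-1}$, after powers of $x=z+\xi$ are expanded in nonnegative powers of $\xi$. We have
$$\sT^{\bar\sigma}(g_1g_2)=\tau_{g_1}(\pt)\tau_{g_2}(\bar\sigma)+\tau_{g_1}(\bar\sigma)\tau_{g_2}(\pt).$$
Among the generators of $\mathbb A$, the derivation in $\widetilde\sL_F^{\bar\sigma}$ acts only on the $b_k(1)$. In particular it kills $z$, so we may take $F=\xi^m$ in \eqref{W2}. Applied to $\sa_jD$, that identity reads
\begin{equation}\label{loop}
\Big\langle\Res\big[FY\,(2\sa_jU-j\,x^{-j-1})\big]D\Big\rangle=c_j\big(\Res[FY/x]\,D\big).
\end{equation}
Both sides vanish for $m>d+1$, for reasons of degree. Since $D$ is arbitrary, we may take for $F$ a power series in $\xi$ with coefficients in $\mathcal R$. We choose $F=x^{-i}\rho_*/Y_+$ with $i\ge0$, so that $FY=x^{-i}\rho_*/\rho$.

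If $G$ is a series in negative powers of $\xi$, the residue theorem shows that $\Res[x^{-m}G]$ is minus the coefficient of $x^{m-1}$ in the expansion of $G$ at $x=0$. In particular $U$ expands as $-\sum_{m\ge1}\sa_m'x^{m-1}$. Thus \eqref{loop} becomes
$$2\sum_{m=1}^i\langle\sa'_m\sa_j\,\kappa_{i-m}D\rangle+j\langle\kappa_{i+j}D\rangle=-c_j(\kappa_iD).$$
For $i=0$ this says $c_j(D)=-j\langle\kappa_jD\rangle$. Substituting back,
\begin{equation}\label{twopoint}
2\sum_{m=1}^i\langle\sa'_m\sa_j\,\kappa_{i-m}D\rangle=j\,\big\langle(\kappa_i\kappa_j-\kappa_{i+j})D\big\rangle.
\end{equation}

(a) We have found $c_1(D)=\langle\varrho_1D\rangle$ for each choice of $\sigma$. So \eqref{W1} gives
$$\langle\partial_zD\rangle=p\,\langle\varrho_1D\rangle,$$
and this also holds for $p=0$. Replacing $D$ by $\rho_*^{-p}D$, we get $\langle\rho_*^{-p}\partial_zD\rangle=0$. It remains to note that $\partial_z$ is surjective on $\mathbb A=\mathbb B[z]$.

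(b) Take $i=1$ in \eqref{twopoint}. Separately, take $j=1$, form the generating series in $x^i$, and multiply by $\varrho$. The results are
$$2\langle\sa_1'\sa_jD\rangle=j\,\langle(\kappa_1\kappa_j-\kappa_{j+1})D\rangle,\qquad2\langle\sa_j'\sa_1D\rangle=\langle\varrho_{j+1}D\rangle.$$
Both right sides are real. On the other hand, in the cohomology of a resolution of $\sM$,
$$\sa_j=\sum_{k\ge2}(-j)^k\int_S\sigma\ch_k,\qquad\sa_j'=\sum_{k\ge2}(-j)^{k-2}\int_S\bar\sigma\ch_k.$$
So the complex conjugate of $\sa_1'\sa_j$ is $j^2\sa_j'\sa_1$. It follows that
$$j\varrho_{j+1}\equiv\kappa_1\kappa_j-\kappa_{j+1}\quad(j\ge1),\qquad\text{that is,}\qquad x\varrho'-\varrho\equiv(\kappa_1x-1)\kappa.$$
Multiplying by $\varrho$ gives $(\frac x2\frac d{dx}-1)\varrho^2\equiv\kappa_1x-1$. Hence the coefficients of $x^m$ in $\rho^2$ are $\equiv0$ for $m\ge3$.

Write $\rho^2=\xi^2+Q_1\xi+Q_2+\sum_{j\ge3}Q_j\xi^{2-j}$. For $D\in\widehat{\mathbb A}$, consider the finite sum
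$$\sum_{j\ge3}\big\langle Q_j(-z)^{2-j}D\big\rangle\,(1-\zeta)^{2-j}.$$
For $m\ge3$, its $\zeta^m$ coefficient is the bracket of $z^mD$ times the $x^m$ coefficient of $\rho^2$, which is zero. The sum is thus a polynomial in $\zeta$ vanishing at infinity, so it is zero. Setting $\zeta=0$ shows that $\rho_*^2\equiv z^2-Q_1z+Q_2$. We take this operator as $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $D\in\mathbb A$. For $p=0$ the theorem is Proposition \ref{solve}(a). For even $p>0$,
$$\langle D\rangle=\langle\rho_*^{-p}Q^{p/2}D\rangle=0.$$
For odd $p$, evaluate the identity $YD=\rho^{-1}Y_+D$ at $\xi=-z$. This is legitimate: by weight, $Y_+D$ is a polynomial in $\xi$ with coefficients in $\mathbb A$. Let $D'\in\mathbb A$ be its value. The polar part of $Y$ evaluates to $-2\tau_{1/x}(\pt)$. The remaining part evaluates to $\sum_kk(-z)^{k-1}\partial/\partial b_k(1)$. This derivation sends $\tau_g(1)$ to $g'(0)$ for every polynomial $g(x)$ and kills the other generators, so it is $\partial$. Therefore
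$$\langle\partial D-2\,\cE_o^\vee\cdot D\rangle=\langle\rho_*^{-1}D'\rangle=\langle\rho_*^{-p}Q^{(p-1)/2}D'\rangle=0.\qedhere$$
\end{proof}

\section{Examples}\label{examples}

\subsection{Level one in arbitrary rank}
Let $v$ be the class of the ideal sheaf of $m$ points, so that $r=1$ and $\Delta(v)=m$. A class $w$ of rank $s$ is orthogonal to $v$ when $\chi(w)=sm$. Suppose $L=c_1(w)/s$ satisfies the positivity condition of Theorem \ref{main} or Theorem 1$^*$(ii). Then
$$\chi(\fM_w,\Theta_v)=\chi\big(S^{[m]},\det w^{[m]}\big).$$
So the universal series for Hilbert schemes of points \cite{EGL,GM} calculate the level one Verlinde numbers in every rank, in this range. For $m=0$ and $m=1$ we find
$$\chi(\fM_w,\Theta_{\cO})=1,\qquad\chi(\fM_w,\Theta_{I_o})=\chi(S,\det w).$$
The first equality is the numerical analogue of the uniqueness of the level one theta function on the moduli space of bundles of slope $g-1$ over a curve.

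\subsection{The first correction on the plane}
Let $S=\mathbb P^2$, and keep $v$ as above, with $m$ even and large. Let $w$ have rank $2$, degree $m-3$ and Euler characteristic $2m$. Thus $B=0$ and $\Delta(v)=2\ell+3$. We show that
\begin{equation}\label{defect}
\big|\chi(\fM_v,\Theta_w)-\chi(\fM_w,\Theta_v)\big|=\binom{a+1}2,\qquad a=\binom{m-1}2.
\end{equation}
The linear dependence on $\Delta(v)$ in Theorem \ref{main} is therefore of the right order.

Admissible bundles $V$ exist by \eqref{discV}. Here $h_0=(m-3)/3$, and Riemann-Roch gives
$$3\big(P_H(h_0-1)-\Delta(V)\big)=\chi(V,\cO(-1))=1.$$
The induction in the proof of Theorem \ref{wall} shows that all chambers of height less than $h_0-1$ are null. This covers the quadratic walls of $(V^\vee,w)$. The walls of $(V,v)$ which remain lead to classes $u$ of rank one and degree $-1$, with $e(u)=-\Delta(u)$. Their chambers are null unless $u=[\cO(-1)]$. In that case they have the invariants of the first chamber, whose virtual class is one point.

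So only one wall term survives on each side. It has $T=\cO_\Lambda(-m)$, for a line $\Lambda$ varying in the dual plane. The two terms in \eqref{nal} are the constant terms of the expansions, at $0$ and at $\infty$, of a single rational function of the character scaling $T$. Their difference is its residue at $1$. The complexes \eqref{moving} have ranks $-m-2$ and $m+1$, with sum $-1$. By Riemann-Roch, the residue is, up to sign, the second Segre number of
$$R\Hom(F_0^\vee,T)+\big(R\Hom(T,\cO(-1))[1]\big)^\vee,\qquad F_0=V^\vee-\cO(1).$$
Modulo trivial summands, this class on the dual plane is $\cO(-1)$ taken with multiplicity
$$\chi(\cO(m))-\chi(F_0(-m-1))=\binom{m+2}2-3m=a.$$
Its second Segre number is $\binom{a+1}2$. By Theorem \ref{vanishing} and \eqref{push}, the first chambers of $(V,v)$ and $(V^\vee,w)$ calculate the two Verlinde numbers. This proves \eqref{defect}.

\section{The triangle on a surface}

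Bertram, Goller and Johnson \cite{BGJ} proposed to count finite Quot schemes on del Pezzo surfaces, following the proof of strange duality for curves by Marian and Oprea \cite{MO1}. For rank one quotients, Johnson \cite{J} expressed the expected count as a Chern number of the Hilbert scheme, and Goller and Lin \cite{GL} justified this using the space $\sQ(V,v)$. G\"ottsche and Mellit \cite{GM} proved the correspondence between these Chern numbers and Verlinde numbers. The first two equalities of \eqref{triangle} for $r=1$ are thus essentially contained in these papers. In higher rank, a Segre-Verlinde correspondence was conjectured by G\"ottsche and Kool \cite{GK}, and proved for $K3$ surfaces by Oberdieck \cite{O}.

The symmetry $\chi(\fM_v,\Theta_w)=\chi(\fM_w,\Theta_v)$ is the numerical form of Le Potier's strange duality. It is suggested in \cite[\S3.1]{G}, and a virtual version motivates conjectures in \cite{GM}. It has been verified in special geometries by calculating both sides, notably for $K3$ and abelian surfaces \cite{MO2}; see also \cite{GY} for rational surfaces. Our argument calculates neither side. It follows the strategy of Thaddeus \cite{T} and Marian \cite{M} of varying the stability of pairs, in the $K$-theoretic setting of \cite{H2,KM}.

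When $p=0$, identity \eqref{triangle} reproduces the triangle of \cite{M}. When $p>0$, the Quot scheme still carries both of the other vertices, through different insertions. The Verlinde number is given by \eqref{witten}. If $\gcd(r,c_1(v)\cdot H)=1$ and $L\cdot H>0$, then Theorem \ref{wall}(a), applied to $(\det\cE_o-1)^p$, gives the Segre number:
$$\int_{[\sQ(V,v)]^\vir}c_1(\cE_o)^p=r^p\int_{[\sM_v]^\vir}s(\alpha_\sM),$$
where on the right the universal sheaf is normalized by $c_1(\cE_o)=0$.

All the results above concern Euler characteristics. They do not assert that the strange duality map between spaces of sections is an isomorphism. We have also not treated irregular surfaces, where the odd cohomology of $S$ enters Proposition \ref{ward}.

\end{document}
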